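\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage{geometry}
\usepackage{tikz}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DS}{\textsc{Delay Scheduling}}
\newcommand{\BDS}{\textsc{Bounded Delay Scheduling}}
\newcommand{\PS}{\textsc{Preemptive Scheduling}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Scheduling with Unit Communication Delays]{Tight Inapproximability of Scheduling with Unit Communication Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a computation is spread over several processors, a task has to wait for data produced elsewhere.
We consider the basic model of this situation, in which tasks and communications take one time unit each, and the goal is to minimize the makespan under precedence constraints.
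For an unlimited number of processors, a $\frac43$-approximation and a hardness bound of $\frac76$ have been known since the 1990s.
We close this gap, proving that no constant ratio below $\frac43$ is achievable unless $\mathrm{P}=\mathrm{NP}$.
When the number of processors is part of the input, we combine our construction with a recent hardness result for preemptive scheduling to raise the lower bound from $\frac54$ to $\frac73$, which is also tight.
For every rational delay $c\in(0,1]$, we show that the two thresholds are $\frac{2+2c}{2+c}$ and $\frac{4+3c}{2+c}$.
\end{abstract}

\maketitle

\section{Introduction}

Scheduling dependent tasks in the presence of communication delays is a classical problem, introduced by Rayward-Smith~\cite{RS87} and by Papadimitriou and Yannakakis~\cite{PY90}.
It captures a basic trade-off in parallel computing: tasks placed on different processors can run simultaneously, but they pay for the data they exchange.
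Its approximability is the subject of Open Problem~3 in the list of Schuurman and Woeginger~\cite{SW99}.
We study the case in which all tasks have unit length and the delay is at most one.

Fix a rational number $c$ with $0<c\le 1$, the \emph{delay}.
Let $D$ be a directed acyclic graph, or \emph{dag}, whose vertices are called \emph{tasks}.
A \emph{schedule} of $D$ gives each task $v$ a processor and a starting time $f(v)\ge0$.
Tasks on the same processor must occupy disjoint intervals $[f(v),f(v)+1)$.
For each arc $uv$, we require $f(v)\ge f(u)+1$ if $u$ and $v$ are on the same processor, and $f(v)\ge f(u)+1+c$ otherwise.
The \emph{makespan} of the schedule is $\max_v f(v)+1$.

In the \DS\ problem, we are given $D$ and want a schedule of minimum makespan, using as many processors as we like.
In \BDS, the input also specifies the number of available processors.
For $c=1$, these are the UET-UCT problems, usually written $\mathrm{P}\infty\,|\,\mathrm{prec},p_j=1,c=1\,|\,C_{\max}$ and $\mathrm{P}\,|\,\mathrm{prec},p_j=1,c=1\,|\,C_{\max}$.
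We write $\opt(I)$ for the optimal makespan of an instance $I$, and we set
\[
\lambda \ := \ \frac{2+2c}{2+c}\;.
\]
Thus $1<\lambda\le\frac43$, with $\lambda=\frac43$ for $c=1$.

For $c=1$, Hoogeveen, Lenstra, and Veltman~\cite{HLV94} proved that, unless $\mathrm{P}=\mathrm{NP}$, no ratio below $\frac76$ is achievable for \DS, and no ratio below $\frac54$ is achievable for \BDS.
Munier and K\"onig~\cite{MK97} gave a $\frac43$-approximation for the former by rounding a linear program.
Hanen and Munier~\cite{HM01} treated all small delays, for which this rounding has ratio $\lambda$.
They also showed that an $\alpha$-approximation for unlimited processors yields ratio $1+(1-\frac1m)\alpha$ on $m$ processors.
For $c=1$ this gives a $\frac73$-approximation.
To our knowledge, none of these bounds has been improved.

More recent work concerns larger delays.
Davies et al.~\cite{DKRTZ20} obtained a polylogarithmic approximation for an arbitrary uniform delay.
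For delays that depend on the arc, superconstant lower bounds were given by Davies et al.~\cite{DKRSTZ22} and by Guruswami, Ren, and Tang~\cite{GRT26}.
In the absence of delays, Bazzi and Norouzi-Fard~\cite{BN15} showed that the ratio $2$ is optimal even with preemption, under a hypothesis on layered graphs.
Jansen and Ohnesorge~\cite{JO26} recently obtained that conclusion assuming only $\mathrm{P}\ne\mathrm{NP}$.

In Sections~\ref{sec:reduction} and~\ref{sec:ratio}, we prove that \DS\ is NP-hard to approximate within $\lambda-\eps$ for every $\eps>0$.
So the algorithm of Munier and K\"onig is optimal.
The only external result needed is the standard hardness of \textsc{Label Cover}.
The proof uses a hard instance as a building block for a slightly harder one.
Self-improving reductions are familiar from other problems, such as the longest path problem~\cite{KMR97}.
Here the improvement comes from the promise problem $(2+\eps)$-SAT of Austrin, Guruswami, and H{\aa}stad~\cite{AGH17}, and it remains available as long as the gap is below $\lambda$.
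In Section~\ref{sec:bounded}, we use the result of Jansen and Ohnesorge to deduce that the threshold for \BDS\ is $1+\lambda$.
Section~\ref{sec:future} lists a few remaining questions.

\section{The reduction}
\label{sec:reduction}

With unlimited processors, only the starting times matter.
Given $f\colon V(D)\to\mathbb{R}$, call an arc $uv$ \emph{short} if $f(v)-f(u)<1+c$.
We say $f$ is a \emph{timetable} of $D$ if $f(v)-f(u)\ge1$ for every arc $uv$, and no two short arcs have the same tail or the same head.
The next observation is standard.

\begin{lemma}\label{lem:timetable}
The starting times of a schedule form a timetable.
Conversely, every nonnegative timetable of $D$ gives the starting times of a schedule on at most $|V(D)|$ processors.
\end{lemma}
\begin{proof}
In a schedule, the ends of a short arc share a processor.
If $uv$ and $uw$ were distinct short arcs, then $v$ and $w$ would share a processor and satisfy $|f(v)-f(w)|<c\le1$, which is impossible.
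The same argument applies to a common head.
Conversely, the short arcs of a timetable split $V(D)$ into directed paths, possibly trivial, and we give each path its own processor.
\end{proof}

We encode an assignment to $n$ Boolean variables as a vector $\xi\in\{-1,1\}^n$, and a \emph{literal} as a vector $\ell\in\{\pm e_1,\ldots,\pm e_n\}$, where $e_i$ is the $i$th unit vector.
The literal $\ell$ is true if $\ip{\ell}{\xi}=1$.
A \emph{$k$-clause} is a sequence of $k$ literals, not necessarily distinct, and it is \emph{falsified} if all of them are false.
Throughout, $\varphi$ denotes an instance of 3-SAT.

We need a gap version of the hardness of $(2+\eps)$-SAT.
The argument is essentially that of Austrin, Guruswami, and H{\aa}stad~\cite{AGH17}, and we include it to obtain the exact form that we use.

\begin{lemma}\label{lem:sat}
For every even $k\ge4$, there are a rational $\beta\in(0,1)$ and a polynomial-time algorithm that maps $\varphi$ to a nonempty list $\psi$ of $k$-clauses with the following properties.
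\begin{enumerate}[(i)]
\item If $\varphi$ is satisfiable, some assignment makes at least $\frac k2-1$ entries of each clause of $\psi$ true.
\item If $\varphi$ is unsatisfiable, every assignment falsifies at least a fraction $\beta$ of the clauses of $\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
An instance of \textsc{Label Cover} is a bipartite graph with a map $\pi_{uv}\colon[L]\to[L]$ for each edge $uv$, where $u$ is on the left side.
A labeling of the vertices satisfies $uv$ if $\pi_{uv}$ sends the label of $u$ to the label of $v$.
By the PCP theorem~\cite{ALMSS98} and parallel repetition~\cite{Raz98}, there is a constant $L=L(k)$ for which we can compute from $\varphi$, in polynomial time, an instance with this gap.
If $\varphi$ is satisfiable, some labeling satisfies all edges.
Otherwise, every labeling satisfies at most a fraction $2/k^2$ of them.

For each vertex $w$ and each pair $\{S,\overline S\}$ of complementary subsets of $[L]$, create a variable whose two literals are $[w,S]$ and $[w,\overline S]$.
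For an edge $uv$, say that $a\in[L]$ \emph{supports} $[u,S]$ if $a\in S$, and supports $[v,S]$ if $\pi_{uv}(a)\in S$.
The clauses of $uv$ are all sequences of $k$ literals of $u$ and $v$ in which every $a\in[L]$ supports at least $\frac k2-1$ entries.
Each edge has at least one and at most $2^{k(L+1)}$ clauses, and $\psi$ is the concatenation of these lists.
For~(i), take a labeling that satisfies all edges, and make $[w,S]$ true when $S$ contains the label of $w$.

For~(ii), fix an assignment, and call an edge \emph{clean} if none of its clauses is falsified.
A clean edge $uv$ has the following property.
\begin{itemize}
\item[($*$)] In each sequence of $k$ true literals of $u$ and $v$, some label supports more than $\frac k2+1$ entries.
\end{itemize}
Indeed, otherwise their negations would form a falsified clause of $uv$.

For each vertex $w$, choose an inclusion-minimal set $S_w$ such that $[w,S_w]$ is true.
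Let $uv$ be clean.
Applying $(*)$ to $\frac k2$ copies of each of $[u,S_u]$ and $[v,S_v]$, we find $a\in S_u$ with $\pi_{uv}(a)\in S_v$.
Next, let $w\in\{u,v\}$ and suppose that $S_w$ has distinct elements $b_1,\ldots,b_{k/2}$.
By minimality, the literals $[w,\overline{S_w}\cup\{b_r\}]$ are all true.
Add to them $\frac k2$ copies of $[w,S_w]$.
Every label lies in at most $\frac k2+1$ of these $k$ sets, contrary to $(*)$.
Hence $|S_u|,|S_v|<\frac k2$.

Label each vertex $w$ independently and uniformly from $S_w$, or arbitrarily if $S_w$ is empty.
Each clean edge is satisfied with probability at least $4/k^2$.
So at most half of the edges are clean, and (ii) holds with $\beta=2^{-k(L+1)-1}$.
\end{proof}

Our building block is a dag that can be traversed quickly only if $\varphi$ is satisfiable.
Let $Y\ge4$ be an integer and let $\rho>0$.
A \emph{$(Y,\rho)$-link} for $\varphi$ is a dag $H$ with a source $s$ and a sink $t$, in which every task lies on a path from $s$ to $t$, and such that:
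\begin{enumerate}
\item[(L1)] if $\varphi$ is satisfiable, some timetable of $H$ has $f(t)-f(s)=Y$ and no short arc incident to $s$ or $t$;
\item[(L2)] if $\varphi$ is unsatisfiable, every timetable of $H$ has $f(t)-f(s)\ge\rho Y$.
\end{enumerate}
For example, a directed path with two arcs is a $(4,\frac12)$-link for every $\varphi$.
If we put $r$ copies of a $(Y,\rho)$-link \emph{in series}, identifying the sink of each copy with the source of the next, we get an $(rY,\rho)$-link.

Fix a $(Y,\rho)$-link $H$.
For a real $d\ge Y$, a \emph{wait of length $d$} from a task $u$ to a task $v$ consists of $\lfloor d/Y\rfloor$ new copies of $H$ in series, with the first source identified with $u$ and the last sink identified with $v$.
Since a sink can always be postponed, waits behave as follows.
\begin{enumerate}
\item[(W1)] If $\varphi$ is satisfiable, any values with $f(v)-f(u)\ge d$ extend to a timetable of the wait with no short arc incident to $u$ or $v$.
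\item[(W2)] If $\varphi$ is unsatisfiable, every timetable has $f(v)-f(u)\ge\rho Y\lfloor d/Y\rfloor\ge\rho(d-Y)$.
\end{enumerate}

We now describe the procedure \textsc{Amplify}, which builds a better link out of waits.
It depends on an integer $q\ge2$, which controls the accuracy.
Set $k:=10q$, take $\beta$ and $\psi$ from Lemma~\ref{lem:sat}, and let $n$ be the number of variables of $\psi$.
The constants
\[
R:=5q,\qquad K:=\bigl(2(k+1)R+1\bigr)^k,\qquad \eta:=\frac{\beta}{42q^2K},\qquad M:=\left\lceil\frac{24q}{\eta}\right\rceil
\]
depend only on $q$.
The remaining parameters scale with $Y$:
\[
g:=4qY,\qquad h:=\frac{cg}2\le 2qY,\qquad B:=5q^2Y,\qquad \Delta:=21q^2Y .
\]
We also write $\mu:=1+\frac c2$, so that $\lambda\mu=1+c$.

Let $Z:=\{z\in\mathbb{Z}^n:\|z\|_1\le(k+1)R\}$.
Two points $z,z'\in Z$ are \emph{neighbors} if $\|z-z'\|_1=1$.
To each clause $C=(\ell_1,\ldots,\ell_k)$ of $\psi$ we associate the point
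\[
z_C \ := \ -R\,(\ell_1+\cdots+\ell_k) \ \in \ Z .
\]
The new dag has a task $p_j(z)$ for each \emph{layer} $j\in\{0,\ldots,M\}$ and each $z\in Z$.
An assignment $\xi$ is meant to be encoded by starting $p_j(z)$ at time $j\Delta+h\ip z\xi$.
Two gadgets penalize a timetable that does not commit to a sign for $\xi_i$.

A \emph{fork} at $(j,z,i)$ has a new task $(a,b)$ for each pair of nonnegative integers with $a+b\le B$.
It has an arc from $p_j(z)$ to $(0,0)$ and, whenever $a+b<B$, arcs from $(a,b)$ to $(a+1,b)$ and to $(a,b+1)$.
Moreover, for each task $(a,b)$ and each $\sigma\in\{-1,1\}$, it has a wait from $(a,b)$ to $p_{j+1}(z+\sigma e_i)$ of length
\begin{equation}\label{eq:d}
d(a,b,\sigma) \ := \ \Delta-2-\mu(a+b)-\frac c2\,\bigl|\sigma g-(a-b)\bigr| .
\end{equation}
Figure~\ref{fig:fork} illustrates this gadget.

\begin{figure}[htb]
\centering
\begin{tikzpicture}[xscale=1.2,yscale=.5,>=latex]
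\foreach \x/\y in {0/0,1/0,0/1,2/0,1/1,0/2,3/0,2/1,1/2,0/3}
  \node[circle,fill,inner sep=1.4pt] (v\x\y) at (\x+\y,\x-\y) {};
\foreach \x/\y in {00/10,10/20,20/30,01/11,11/21,02/12} \draw[->] (v\x)--(v\y);
\foreach \x/\y in {00/01,01/02,02/03,10/11,11/12,20/21} \draw[->,very thick] (v\x)--(v\y);
\node (r) at (-1.5,0) {$p_j(z)$};
\node (up) at (6,2) {$p_{j+1}(z+e_i)$};
\node (dn) at (6,-2) {$p_{j+1}(z-e_i)$};
\draw[->] (r)--(v00);
\draw[->,dashed] (v21)--(up.west);
\draw[->,dashed] (v21)--(dn.west);
\end{tikzpicture}
\caption{A fork, drawn with $B=3$. The waits are dashed and are shown for one task only. The bold arcs will be the short ones when $\xi_i=1$.}
\label{fig:fork}
\end{figure}

A \emph{join} at $(j,z,i)$ is the mirror image of a fork, with its own tasks $(a,b)$.
It has an arc from $(0,0)$ to $p_{j+1}(z)$ and, whenever $a+b<B$, arcs from $(a+1,b)$ and from $(a,b+1)$ to $(a,b)$.
For each $(a,b)$ and each $\sigma$, it has a wait of length $d(a,b,\sigma)$ from $p_j(z-\sigma e_i)$ to $(a,b)$.
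Algorithm~\ref{alg:amplify} assembles these parts.

\begin{algorithm}[htb]
\begin{algorithmic}
\Require{a $(Y,\rho)$-link $H$ for $\varphi$, with $\rho\le\lambda-\frac1q$}
\Ensure{a $\bigl((M+12q)\Delta,\ \rho+\eta\bigr)$-link for $\varphi$}
\State create tasks $s$, $t$, and $p_j(z)$ for $0\le j\le M$ and $z\in Z$
\State add arcs from $s$ to $p_0(z)$ and from $p_M(z)$ to $t$, for all $z\in Z$
\For{$j=0,\ldots,M-1$}
  \For{each $z\in Z$}
    \State add a wait of length $\Delta$ from $p_j(z)$ to $p_{j+1}(z)$
  \EndFor
  \For{each ordered pair $(z,z')$ of neighbors in $Z$}
    \State add a wait of length $\Delta-h$ from $p_j(z)$ to $p_{j+1}(z')$
  \EndFor
  \For{each clause $C$ of $\psi$}
    \State add a wait of length $\Delta-2Rh$ from $p_j(z_C)$ to $p_{j+1}(0)$
  \EndFor
  \For{each $z\in Z$ and $i\in[n]$ such that $z+e_i\in Z$ and $z-e_i\in Z$}
    \State add a fork and a join at $(j,z,i)$
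  \EndFor
\EndFor
\State \Return the resulting dag $H'$
\end{algorithmic}
\caption{\textsc{Amplify}($H$, $Y$)}
\label{alg:amplify}
\end{algorithm}

All waits are well defined.
Indeed, $2Rh\le20q^2Y$ and $d(a,b,\sigma)\ge\Delta-2-2B-h$, so every length is at least $Y$.
Each gadget leads from one layer to the next.
Hence $H'$ is acyclic, and each of its tasks lies on a path from $s$ to $t$.
For fixed $q$ and $Y$, the set $Z$ has polynomial size and each wait has at most $21q^2$ copies of $H$.
So \textsc{Amplify} runs in time polynomial in the sizes of $\varphi$ and $H$.

\section{Inapproximability ratio}
\label{sec:ratio}

Let $H$ be a $(Y,\rho)$-link for $\varphi$ with $\rho\le\lambda-\frac1q$.
Let $H'$ be the output of \textsc{Amplify}($H$, $Y$), and let $Y':=(M+12q)\Delta$.
We first verify~(L1) for $H'$.

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then $H'$ has a timetable with $f(t)-f(s)=Y'$ and no short arc incident to $s$ or $t$.
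\end{lemma}
\begin{proof}
Take $\xi$ as in Lemma~\ref{lem:sat}(i).
For each clause $C=(\ell_1,\ldots,\ell_k)$ we have $\sum_r\ip{\ell_r}\xi\ge-2$, and so $\ip{z_C}\xi\le2R$.
Set
\[
f(s):=-6q\Delta,\qquad f(p_j(z)):=j\Delta+h\ip z\xi,\qquad f(t):=(M+6q)\Delta .
\]
Since $|h\ip z\xi|\le 2qY(k+1)R\le105q^3Y\le 6q\Delta-2$, no arc incident to $s$ or $t$ is short.
For each wait of length $\Delta$, $\Delta-h$, or $\Delta-2Rh$ between two layers, the times of its ends differ by at least its length.

Consider the fork and the join at $(j,z,i)$, and let
\[
\tau(a,b) \ := \ 2+\mu(a+b)+\frac c2\,\xi_i\,(a-b).
\]
Start task $(a,b)$ of the fork at time $f(p_j(z))+\tau(a,b)$, and task $(a,b)$ of the join at time $f(p_{j+1}(z))-\tau(a,b)$.
Incrementing one of the two coordinates raises $\tau$ by $1$, and incrementing the other raises it by $1+c$.
Which coordinate is which depends only on $\xi_i$.
So the short arcs among these tasks form vertex-disjoint paths.
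The arc between $(0,0)$ and its layer is not short, because $\tau(0,0)=2$.
In both gadgets, the times of the ends of the wait indexed by $(a,b,\sigma)$ differ by
\[
\Delta+\sigma h\xi_i-\tau(a,b) \ = \ \Delta-2-\mu(a+b)+\frac c2\,\xi_i\bigl(\sigma g-(a-b)\bigr) \ \ge \ d(a,b,\sigma).
\]
Finally, extend $f$ to every wait using~(W1).
Distinct waits have no inner task in common, and no wait has a short arc at its ends.
Thus the result is a timetable.
\end{proof}

For the next two lemmas, suppose that $\varphi$ is unsatisfiable, and fix a timetable $f$ of $H'$.
The \emph{excess} of a point $z$ in layer $j$ is
\[
E_j(z) \ := \ f(p_j(z))-\rho j\Delta .
\]

\begin{lemma}\label{lem:step}
The following hold for $0\le j<M$.
\begin{enumerate}[(a)]
\item $E_{j+1}(z)\ge E_j(z)$ for all $z\in Z$.
\item $E_{j+1}(z')\ge E_j(z)-(4q-1)Y$ for all neighbors $z,z'\in Z$.
\item $E_{j+1}(0)\ge E_j(z_C)-(8qR-1)Y$ for every clause $C$.
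\item If $z$, $z+e_i$, and $z-e_i$ are in $Z$, then there are $\sigma,\sigma'\in\{-1,1\}$ such that
\[
E_{j+1}(z+\sigma e_i)\ge E_j(z)+2Y \qquad\text{and}\qquad E_{j+1}(z)\ge E_j(z-\sigma'e_i)+2Y .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Item~(a) follows from~(W2), because $\Delta$ is a multiple of $Y$.
Items~(b) and~(c) also follow from~(W2), because $\rho\le\frac43$ and $q\ge2$ give
\begin{align*}
\rho(h+Y) & \ \le \ \tfrac43(2q+1)Y \ \le \ (4q-1)Y, \\
\rho(2Rh+Y) & \ \le \ \tfrac43(4qR+1)Y \ \le \ (8qR-1)Y .
\end{align*}

For~(d), consider the fork at $(j,z,i)$.
If $a+b<B$, then at least one of the arcs from $(a,b)$ to $(a+1,b)$ and to $(a,b+1)$ is not short.
Walk from $(0,0)$ along such arcs, and stop at the first task $(a,b)$ with $|a-b|=g$ or $a+b=B$.
This task starts no earlier than $f(p_j(z))+(1+c)(a+b)$.
Choose $\sigma$ with $\sigma(a-b)\ge0$, so that $|\sigma g-(a-b)|=g-|a-b|$.
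By~(W2) and~\eqref{eq:d},
\begin{align}
E_{j+1}(z+\sigma e_i)-E_j(z)
 & \ \ge \ (1+c)(a+b)+\rho\bigl(d(a,b,\sigma)-Y\bigr)-\rho\Delta \nonumber\\
 & \ = \ \mu(\lambda-\rho)(a+b)-\frac{\rho c}2\bigl(g-|a-b|\bigr)-\rho(Y+2) \nonumber\\
 & \ \ge \ \frac{a+b}q-\frac23\bigl(g-|a-b|\bigr)-2Y , \label{eq:gain}
\end{align}
where~\eqref{eq:gain} uses $\lambda-\rho\ge\frac1q$, $\rho\le\frac43$, and $Y\ge4$.
If $|a-b|=g$, then $a+b\ge g$, and~\eqref{eq:gain} is at least $4Y-2Y=2Y$.
If $a+b=B$, then~\eqref{eq:gain} is at least $5qY-\frac83qY-2Y\ge2Y$.

In the join, walk backwards from $(0,0)$ along arcs that are not short, with the same stopping rule.
The task $(a,b)$ reached starts no later than $f(p_{j+1}(z))-(1+c)(a+b)$.
If $\sigma'(a-b)\ge0$, the same computation bounds $E_{j+1}(z)-E_j(z-\sigma'e_i)$ from below by $2Y$.
\end{proof}

We will show that the excess must keep growing somewhere.
In the spirit of coarse differentiation~\cite{EFW12}, we examine the places where it is nearly constant in time.
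For a clause $C$, let $Z_C$ be the set of points of $Z$ whose nonzero coordinates all correspond to variables of $C$.
Then $0,z_C\in Z_C$ and $|Z_C|\le K$.
Call $C$ \emph{quiet} in layer $j<M$ if
\[
E_{j+1}(z) \ \le \ E_j(z)+Y \qquad\text{for all } z\in Z_C .
\]
Each layer defines an assignment $\xi^j$, where $\xi^j_i:=1$ if $E_j(e_i)\ge E_j(-e_i)$, and $\xi^j_i:=-1$ otherwise.

\begin{lemma}\label{lem:quiet}
A clause that is quiet in layer $j$ is not falsified by $\xi^j$.
\end{lemma}
\begin{proof}
Let $C=(\ell_1,\ldots,\ell_k)$ be quiet in layer $j$, and write $E$ for $E_j$.
By items~(b) and~(c) of Lemma~\ref{lem:step},
\begin{align}
|E(z)-E(z')| & \ \le \ 4qY \qquad\text{for all neighbors } z,z'\in Z_C, \label{eq:lip}\\
E(z_C)-E(0) & \ \le \ 8qRY . \label{eq:return}
\end{align}
Item~(d) gives the following.
\begin{itemize}
\item[($\dagger$)] If $z$, $z+e_i$, and $z-e_i$ are in $Z_C$, then one of the two values $E(z\pm e_i)$ is at least $E(z)+Y$, and the other is at most $E(z)-Y$.
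\end{itemize}

Suppose that $\xi^j$ falsifies $C$.
Let $Z_C^\circ:=\{z\in Z_C:\|z\|_1\le kR\}$, and let $u=-\ell_r$ for some $r$.
We claim that
\begin{equation}\label{eq:rise}
\Gamma(z) \ := \ E(z+Ru)-E(z) \ \ge \ RY \qquad\text{for all } z\in Z_C^\circ .
\end{equation}
The points $z,z+u,\ldots,z+Ru$ lie in $Z_C$.
Applying $(\dagger)$ at the inner points, we see that the $R$ consecutive differences of $E$ along this segment have the same sign, and each has absolute value at least $Y$.
Hence $|\Gamma(z)|\ge RY$.

If $z,z'\in Z_C^\circ$ are neighbors, then~\eqref{eq:lip} gives $|\Gamma(z)-\Gamma(z')|\le8qY<2RY$.
So $\Gamma(z)$ and $\Gamma(z')$ have the same sign.
Every point of $Z_C^\circ$ is joined to $0$ by a sequence of neighbors in $Z_C^\circ$, and thus $\Gamma$ has constant sign.
The literal $u$ is true under $\xi^j$, so $E(u)\ge E(-u)$.
By $(\dagger)$ at the origin, $E(u)>E(0)$.
Therefore $\Gamma(0)>0$, which proves~\eqref{eq:rise}.

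Now let $z_r:=-R(\ell_1+\cdots+\ell_r)$ for $0\le r\le k$.
These points lie in $Z_C^\circ$, with $z_0=0$ and $z_k=z_C$.
By~\eqref{eq:rise},
\[
E(z_C)-E(0) \ = \ \sum_{r=1}^k\bigl(E(z_r)-E(z_{r-1})\bigr) \ \ge \ kRY \ = \ 10qRY ,
\]
which contradicts~\eqref{eq:return}.
\end{proof}

\begin{lemma}\label{lem:amplify}
The dag $H'$ is a $(Y',\rho+\eta)$-link for $\varphi$.
\end{lemma}
\begin{proof}
Property~(L1) is Lemma~\ref{lem:yes}.
For~(L2), let $\varphi$ be unsatisfiable and let $f$ be a timetable of $H'$.
By Lemmas~\ref{lem:sat}(ii) and~\ref{lem:quiet}, in each layer $j<M$, at least a fraction $\beta$ of the clauses are not quiet.
So some clause $C$ fails to be quiet in at least $\beta M$ layers.
As $|Z_C|\le K$, some $z\in Z_C$ satisfies $E_{j+1}(z)>E_j(z)+Y$ for at least $\beta M/K$ values of $j$.
By Lemma~\ref{lem:step}(a), the excess of $z$ never decreases.
Hence
\[
f(t)-f(s) \ \ge \ f(p_M(z))-f(p_0(z)) \ \ge \ \rho M\Delta+\frac{\beta MY}K \ = \ (\rho+2\eta)M\Delta .
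\]
Since $\eta M\ge24q\ge12q(\rho+\eta)$, this is at least $(\rho+\eta)(M+12q)\Delta=(\rho+\eta)Y'$.
\end{proof}

The gain $\eta$ depends on neither $Y$ nor $\rho$, so a constant number of rounds suffices.

\begin{lemma}\label{lem:links}
For every $\rho\in(0,\lambda)$ and every $Y_0$, there are an integer $Y\ge Y_0$ and a polynomial-time algorithm that, given $\varphi$, builds a $(Y,\rho)$-link for $\varphi$.
\end{lemma}
\begin{proof}
Choose $q\ge2$ with $\rho\le\lambda-\frac1q$.
Start with the path with two arcs, and apply \textsc{Amplify} as long as the second parameter of the link is at most $\lambda-\frac1q$.
By Lemma~\ref{lem:amplify}, this ends after at most $\lceil1/\eta\rceil$ rounds.
The parameters of the successive links do not depend on $\varphi$.
So each round takes time polynomial in the size of its input, and the whole process takes polynomial time.
Finally, put enough copies of the last link in series to reach $Y\ge Y_0$.
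\end{proof}

\begin{theorem}\label{thm:main}
For every rational $c\in(0,1]$ and every $\eps>0$, there is an integer $T$ such that it is NP-hard to distinguish instances $D$ of \DS\ with $\opt(D)\le T$ from those with $\opt(D)>(\lambda-\eps)T$.
In particular, for $c=1$ there is no polynomial-time $(\frac43-\eps)$-approximation unless $\mathrm{P}=\mathrm{NP}$.
\end{theorem}
\begin{proof}
Take a positive $\rho$ with $\lambda-\eps<\rho<\lambda$.
Let $D$ be the $(Y,\rho)$-link for $\varphi$ given by Lemma~\ref{lem:links}, with $Y$ so large that $\rho Y>(\lambda-\eps)(Y+1)$, and let $T:=Y+1$.
In any timetable of $D$, task $s$ is the first and task $t$ is the last.
By Lemma~\ref{lem:timetable}, property~(L1) gives $\opt(D)\le T$ if $\varphi$ is satisfiable, and property~(L2) gives $\opt(D)>\rho Y$ otherwise.
\end{proof}

For $c=1$, the timetables that we construct are integral.
So the theorem also holds if starting times are required to be integers.

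The ratio $\lambda$ is attained by the rounding of Munier and K\"onig~\cite{MK97}, which we recall for general $c$.
Minimize $T$ subject to $0\le y(v)\le T-1$ for each task $v$ and $y(v)-y(u)\ge1+c(1-x_{uv})$ for each arc $uv$.
Here $x\ge0$ must sum to at most $1$ over the arcs leaving any task, and likewise over the arcs entering it.
By Lemma~\ref{lem:timetable}, the optimum of this linear program is at most $\opt(D)$.
An arc with $x_{uv}\le\frac12$ has $\lambda(y(v)-y(u))\ge\lambda\mu=1+c$.
Thus $\lambda y$ is a timetable, and its makespan is at most $\lambda\,\opt(D)$.

\section{Using the hardness of preemptive scheduling}
\label{sec:bounded}

Theorem~\ref{thm:main} applies to \BDS\ as well, by allowing one processor per task.
For $c=1$, this already raises the bound from $\frac54$ to $\frac43$.
To reach $1+\lambda$, we combine links with a problem that has no delays.

An instance $I$ of \PS, or $\mathrm{P}\,|\,\mathrm{prec},\mathrm{pmtn},p_j=1\,|\,C_{\max}$, consists of a dag on $n$ unit jobs and a number $m\le n$ of processors.
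A job may be interrupted and resumed on any processor, but it uses at most one processor at a time, and it starts only after its predecessors are complete.
The goal is to minimize the makespan.
Clearly $\opt(I)\ge\max\{1,n/m\}$.
The following result is stated in the paragraph preceding Theorem~3 of the recent preprint~\cite{JO26}.
We use it only in the proof of Theorem~\ref{thm:bounded}.

\begin{theorem}[Jansen and Ohnesorge~\cite{JO26}]\label{thm:JO}
It is NP-hard to approximate \PS\ within any constant ratio smaller than $2$.
\end{theorem}

We also use McNaughton's wrap-around rule~\cite{McN59}.
It schedules independent jobs of lengths $a_1,\ldots,a_n$ preemptively on $m$ processors within any time bound that is at least $\max\{\max_ja_j,\frac1m\sum_ja_j\}$.
If the lengths and the bound are integers, then jobs are started and interrupted only at integer times.

Let $\rho>1$, and let $\delta<\frac12$ be the reciprocal of a positive integer.
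Let $H$ be a $(Y,\rho)$-link for $\varphi$ with $Y\ge3/\delta$.
Given an instance $I$ as above, set
\[
Q:=\frac{n(n+1)}\delta\qquad\text{and}\qquad W:=\frac{|V(H)|}\delta .
\]
A \emph{piece} is a copy of $H$ together with $W$ new, internally disjoint paths from its source to its sink, each with $Y-3$ inner tasks.
The paths carry almost all of the work, while the link controls the duration.
Replace each job of $I$ by a sequence of $Q$ pieces, with an arc from the sink of each piece to the source of the next.
For each arc $jj'$ of $I$, add an arc from the last sink of $j$ to the first source of $j'$.
Let $J$ be the instance of \BDS\ formed by this dag and $m(W+|V(H)|)=(1+\delta)mW$ processors.

\begin{lemma}\label{lem:byes}
If $\varphi$ is satisfiable, then $\opt(J)\le(1+\delta)^2\,QY\,\opt(I)$.
\end{lemma}
\begin{proof}
Take an optimal schedule of $I$.
Let $t_1<\cdots<t_r$ be its distinct completion times, where $r\le n$, and let $t_0:=0$.
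Let $w_j(x)$ be the work done on job $j$ up to time $x$, and set
\[
a_{ij} \ := \ \lfloor Qw_j(t_i)\rfloor-\lfloor Qw_j(t_{i-1})\rfloor .
\]
Then $\sum_ia_{ij}=Q$ for each $j$.
Also, $a_{ij}\le Q(t_i-t_{i-1})+1$ and $\sum_ja_{ij}\le mQ(t_i-t_{i-1})+n$.
By McNaughton's rule, we can place the next $a_{ij}$ pieces of every job $j$ into $\lceil Q(t_i-t_{i-1})\rceil+n$ slots, so that each slot receives at most $m$ pieces, all from distinct jobs.
Do this for $i=1,\ldots,r$ in order.
If $j$ precedes $j'$, then $j'$ is processed only after the completion time of $j$, so all pieces of $j$ get earlier slots than all pieces of $j'$.
The number of slots is at most $Q\,\opt(I)+n(n+1)\le(1+\delta)Q\,\opt(I)$.

Give each slot $Y+2\le(1+\delta)Y$ time units, and give each piece in it $W+|V(H)|$ processors.
Measure time from the beginning of the slot.
Run the copy of $H$ according to~(L1), with its source at time $0$ and its sink at time $Y$.
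Run the inner tasks of each path on a processor of their own, at times $2,\ldots,Y-2$.
The starting times differ by at least $2$ along the first and last arc of each path, and along every arc between pieces.
So this is a schedule of $J$.
\end{proof}

Call a schedule of $J$ \emph{slow} if, in every piece, the sink starts at least $\rho Y$ time units after the source.
By~(L2), all schedules of $J$ are slow when $\varphi$ is unsatisfiable.
Let $\theta:=(1-2\delta)/\rho$, and note that $0<\theta<1$.

\begin{lemma}\label{lem:bno}
From a slow schedule of $J$ with makespan $\Lambda$, one can compute in polynomial time a schedule of $I$ with makespan at most
\[
\frac{\Lambda}{\rho QY}+(1-\theta)\frac nm+\delta .
\]
\end{lemma}
\begin{proof}
Say that a piece \emph{ends} when its sink starts.
Let $t_1<\cdots<t_r$ be the distinct times at which the last piece of some job ends, where $r\le n$.
Set $t_0:=0$ and $\Lambda_i:=t_i-t_{i-1}$.
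Let $a_{ij}$ be the number of pieces of job $j$ that end in $(t_{i-1},t_i]$.
If $j$ precedes $j'$ and $a_{ij},a_{i'j'}>0$, then $i<i'$.
So we obtain a schedule of $I$ by processing, for $i=1,\ldots,r$ in order, an amount $a_{ij}/Q$ of each job $j$ with McNaughton's rule.
Writing $y_i:=\frac1m\sum_ja_{ij}$, phase $i$ takes time $\frac1Q\max\{\max_ja_{ij},\,y_i\}$.

Among the pieces counted by $a_{ij}$, all except possibly the first have their source after $t_{i-1}$.
The inner tasks of their paths are thus executed within $[t_{i-1},t_i]$.
Slowness and the number of processors give, respectively,
\[
(a_{ij}-1)\,\rho Y \ \le \ \Lambda_i \qquad\text{and}\qquad (my_i-n)\,W(Y-3) \ \le \ (1+\delta)mW\Lambda_i .
\]
Let $x_i:=\frac{\Lambda_i}{(1-2\delta)Y}+n$.
Since $\frac{Y-3}{1+\delta}\ge(1-2\delta)Y$, these inequalities imply $a_{ij}\le\theta x_i+1$ and $y_i\le x_i$.
Therefore
\[
\max\bigl\{\max_ja_{ij},\,y_i\bigr\} \ \le \ \theta x_i+(1-\theta)y_i+1 \ \le \ \frac{\Lambda_i}{\rho Y}+(1-\theta)y_i+n+1 .
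\]
To conclude, sum over $i$ and divide by $Q$, using $\sum_i\Lambda_i\le\Lambda$, $\sum_iy_i=Qn/m$, and $n(n+1)=\delta Q$.
\end{proof}

\begin{theorem}\label{thm:bounded}
For every rational $c\in(0,1]$ and every $\eps>0$, \BDS\ has no polynomial-time $(1+\lambda-\eps)$-approximation unless $\mathrm{P}=\mathrm{NP}$.
In particular, for $c=1$ no constant ratio below $\frac73$ is achievable.
\end{theorem}
\begin{proof}
Suppose that $A$ is an $\alpha$-approximation with $\alpha<1+\lambda$.
Choose a rational $\rho$ with $\max\{1,\alpha-1\}<\rho<\lambda$.
As $\delta\to0$, the number
\[
\kappa \ := \ \frac{\alpha(1+\delta)^2}\rho+1-\frac{1-2\delta}\rho+\delta
\]
tends to $1+(\alpha-1)/\rho<2$.
Fix $\delta$ such that $\kappa<2$.
By Theorem~\ref{thm:JO} and the self-reducibility of 3-SAT, there is a polynomial-time procedure that finds a satisfying assignment of any satisfiable formula, provided that its queries to \PS\ are answered with $\kappa$-approximate schedules.

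Given $\varphi$, use Lemma~\ref{lem:links} to build a $(Y,\rho)$-link $H$ for $\varphi$ with $Y\ge3/\delta$.
Run the procedure on $\varphi$, up to its time bound.
To answer a query $I$, build $J$ from $I$ and $H$, and apply $A$ to $J$.
If the resulting schedule is not slow, then $\varphi$ is satisfiable, and we stop and accept.
Otherwise, return the schedule of $I$ given by Lemma~\ref{lem:bno}.
At the end, accept if and only if the procedure has produced an assignment that satisfies $\varphi$.

An unsatisfiable formula is never accepted.
If $\varphi$ is satisfiable, then Lemmas~\ref{lem:byes} and~\ref{lem:bno}, together with $\opt(I)\ge\max\{1,n/m\}$, show that each returned schedule has makespan at most $\kappa\,\opt(I)$.
So either we accept early, or the procedure finds a satisfying assignment.
This decides 3-SAT in polynomial time.
\end{proof}

The algorithm of Hanen and Munier~\cite{HM01} has ratio at most $1+\lambda=\frac{4+3c}{2+c}$.
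Hence the constant in Theorem~\ref{thm:bounded} is also best possible.

\section{Future directions}
\label{sec:future}

The constant $T$ in Theorem~\ref{thm:main} grows very fast as $\eps$ decreases, whereas the bound $\frac76$ already holds for makespan $6$~\cite{HLV94}.
How large must the optimal makespan be before the ratio $\frac43-\eps$ becomes hard?
It would also be good to have a proof of Theorem~\ref{thm:bounded} that starts directly from \textsc{Label Cover}.

Our forks and joins rely on Lemma~\ref{lem:timetable}, which fails for $c>1$, because several successors of a task can then avoid the delay.
Can links be combined with other gadgets to determine the threshold for a fixed larger delay, such as $c=2$?

\end{document}
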